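\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[british]{babel}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}

\begin{document}
\setlist{noitemsep}

\title{Minimal functions and restricted flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the enveloping semigroup of the universal minimal flow, as a quotient of the Samuel compactification, for every non-compact second-countable locally compact group that is connected or has small invariant neighbourhoods. A function belongs to the closed algebra generated by the minimal functions if and only if its orbit closure has a finitary covering property, and this happens if and only if it is a sum of three minimal functions. For subshifts, the covering property amounts to being restricted in the sense of Furstenberg, so that his necessary condition from 1967 is also sufficient. Already for the integers, it follows that every deterministic sequence is a sum of three minimal ones, while two do not suffice. We also show that a metrizable flow is a factor of a subflow of a product of minimal flows precisely when it lies in one proximal cell of a larger flow, and that the square of a single minimal flow will then do.
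\end{abstract}

\maketitle

\section{Introduction}

The universal minimal flow $\mathrm{M}(G)$ of a topological group $G$ sits inside the Samuel compactification $\mathrm{S}(G)$, and much of abstract topological dynamics concerns the relation between the two. For some large groups, this relation is governed by concentration of measure. Gromov and Milman~\cite{GM} proved that $\mathrm{M}(G)$ is a point if $G$ is a L\'evy group, and Schneider~\cite{Sch} showed that a compact concentration limit of asymptotically invariant measures embeds into $\mathrm{S}(G)$ as an invariant subspace, which makes $\mathrm{M}(G)$ metrizable. As noted in~\cite{Sch}, this method cannot reach any non-compact locally compact group, since $\mathrm{M}(G)$ is then never metrizable~\cite[Theorem~A2.2]{KPT}. For these groups one does not expect a concrete model of $\mathrm{M}(G)$. One may still ask exactly how much of $\mathrm{S}(G)$ is determined by $\mathrm{M}(G)$, and this is the question we answer.

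A function on $G$ is \emph{minimal} if it has the form $g \mapsto \Phi(gx)$, where $x$ is a point of a minimal $G$-flow $X$ and $\Phi \in \mathrm{C}(X)$. Let $\mathfrak{A}(G)$ be the closed algebra generated by the minimal functions inside the algebra $\mathrm{RUCB}(G) \cong \mathrm{C}(\mathrm{S}(G))$ of bounded right-uniformly continuous real functions. Its spectrum is the enveloping semigroup $\mathrm{E}(\mathrm{M}(G))$. The study of this algebra goes back to Furstenberg~\cite[Part~III]{Fur}, who conjectured that $\mathfrak{A}(\Z) \neq \ell^{\infty}(\Z)$. This was proved by Glasner and Weiss~\cite{GW}, and for all infinite discrete groups by Glasner, Tsankov, Weiss and Zucker~\cite{GTWZ}. For general groups, the comparison of $\mathrm{S}(G)$ with $\mathrm{E}(\mathrm{M}(G))$ is known as the Ellis problem; see~\cite{Pes,BZ}. The papers~\cite{GW,GTWZ} also identify the interpolation sets of $\mathfrak{A}(G)$ for countable $G$. To our knowledge, no description of the algebra itself has been available, even for $G = \Z$.

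From now on, $G$ is a non-compact second-countable locally compact group, and $d$ is a compatible right-invariant metric on $G$ with compact closed balls. A subset of $G$ is \emph{$r$-separated} if any two of its points are at distance at least $r$.

\begin{definition}\label{def:restricted}
A $G$-flow $Y$ is \emph{restricted} if, for every open cover $\mathcal{U}$ of $Y$ and every $r>0$, there are a finite $r$-separated set $P \subseteq G$ and sets $U_{p} \in \mathcal{U}$ $(p \in P)$ such that
\[
 \forall y \in Y \ \exists p \in P \colon \qquad py \in U_{p} .
\]
\end{definition}

In other words, one can make finitely many guesses about the position of an unknown point, at widely spaced times, and be sure that one of them is right. The notion does not depend on the choice of $d$. Recall that $G$ is \emph{SIN} if its neutral element has a basis of conjugation-invariant neighbourhoods, as is the case for discrete and for abelian groups. For $f \in \mathrm{RUCB}(G)$, let $Y_{f}$ denote the flow obtained by closing the set of right translates of $f$ under locally uniform convergence. Our main result is the following.

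\begin{thm}\label{thm:functions}
Suppose that $G$ is SIN or connected. For $f \in \mathrm{RUCB}(G)$, the following are equivalent.
\begin{itemize}[leftmargin=11mm]
\item[$(1)$] $f \in \mathfrak{A}(G)$.
\item[$(2)$] The flow $Y_{f}$ is restricted.
\item[$(3)$] $f$ is a sum of three minimal functions.
\end{itemize}
Consequently, $\mathrm{E}(\mathrm{M}(G))$ is the greatest restricted $G$-ambit.
\end{thm}

Thus the sums of three minimal functions already form a uniformly closed algebra. The number three cannot be lowered (Proposition~\ref{prop:sharp}). If arbitrary factor maps are allowed in place of addition, then two minimal points are enough.

\begin{thm}\label{thm:flows}
Suppose that $G$ is SIN or connected. For a metrizable $G$-flow $Y$, the following are equivalent.
\begin{itemize}[leftmargin=11mm]
\item[$(1)$] $Y$ is a factor of a subflow of a product of minimal flows.
\item[$(2)$] $Y$ is restricted.
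\item[$(3)$] $Y$ is a factor of a subflow of $X \times X$ for some metrizable minimal flow $X$.
\item[$(4)$] $Y$ is a subflow of a flow containing a point that is proximal to every point of $Y$.
\end{itemize}
\end{thm}

In both theorems, the substantial implication is (2)$\Longrightarrow$(3), and we prove it without assuming that $G$ is SIN or connected. For (1)$\Longrightarrow$(2), some assumption is necessary (Remark~\ref{rem:final}).

Our terminology comes from symbolic dynamics. Let $G$ be countable and discrete, and let $H$ be a non-trivial finite abelian group. Following Furstenberg~\cite{Fur}, see also~\cite[Section~9]{GTWZ}, a subshift $Y \subseteq H^{G}$ is called restricted if $Y + Z \neq H^{G}$ for every proper subshift $Z$. This agrees with Definition~\ref{def:restricted} (Proposition~\ref{prop:furstenberg}). That finite sums of minimal subshifts are restricted is a key step in~\cite{Fur,GTWZ}. We obtain the converse.

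\begin{thm}\label{thm:subshifts}
Let $G$ be a countably infinite discrete group and $H$ a non-trivial finite abelian group. A subshift $Y \subseteq H^{G}$ is restricted if and only if $Y \subseteq X + X + X$ for some minimal subshift $X \subseteq H^{G}$.
\end{thm}

Restrictedness is often easy to check, and the theorems apply to many flows that look nothing like minimal ones.

\begin{cor}\label{cor:examples}
A metrizable $G$-flow $Y$ is a factor of a subflow of the square of a minimal flow in each of the following cases.
\begin{itemize}[leftmargin=11mm]
\item[$(1)$] $G$ is discrete and amenable, and $Y$ has zero topological entropy.
\item[$(2)$] $G$ is SIN or connected, and $Y$ has only finitely many minimal subflows.
\end{itemize}
In both cases, $g \mapsto F(gy)$ is a sum of three minimal functions for all $F \in \mathrm{C}(Y)$ and $y \in Y$. A $\Z$-subshift of finite type, or a $\mathrm{C}^{1+\alpha}$-diffeomorphism of a closed surface, is a factor of a subflow of a product of minimal flows if and only if its topological entropy is zero.
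\end{cor}

The proofs are combinatorial and make no use of concentration. Definition~\ref{def:restricted} is modelled on the separated covering property of minimal flows from~\cite{GTWZ}. For discrete groups, the fact that minimal flows are restricted is a theorem of that paper, and our extension of it adapts Bernshteyn's proof~\cite{Ber} via the Lov\'asz local lemma. Producing minimal flows by planting all admissible patterns in nested tiles is also a known technique; compare~\cite{FT,GJS,GTWZ}. The difficulty in our setting is that, wherever one summand repeats an earlier pattern, the other two have to compensate for an arbitrary piece of $f$ while remaining recurrent themselves. The new ingredient that overcomes it is Proposition~\ref{prop:key}.

The article is organized as follows. Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:restricted} collects the basic properties of restricted flows and shows that minimal flows are among them. Section~\ref{sec:walks} contains the combinatorial core, from which the three theorems are deduced in Section~\ref{sec:codings}. In Section~\ref{sec:entropy} we prove Corollary~\ref{cor:examples} and show that two summands are not enough.

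\section{Metrics, flows, and labelled nets}\label{sec:prelim}

A metric $d$ as above exists by~\cite{Str}. If $G$ is discrete, we take $d$ to be integer-valued. We write $e$ for the neutral element and put $B(r) \defeq \{ g \in G \mid d(g,e) < r \}$. This set is symmetric, and $B(r)h$ is the open $r$-ball about $h$. Bounded $r$-separated sets are finite, and a maximal $r$-separated set $\Lambda$ satisfies $B(r)\Lambda = G$. As $d$ is unbounded, any sequence of finite sets can be moved as far apart as we please by right translations.

A \emph{flow} is a non-empty compact Hausdorff space with a continuous action of $G$, and an \emph{ambit} is a flow with a distinguished point whose orbit is dense. Products carry the diagonal action. On functions, $G$ acts by $(gf)(h) \defeq f(hg)$. The members of $\mathrm{RUCB}(G)$ are the bounded functions that are uniformly continuous for $d$, so each $Y_{f}$ is a metrizable flow by the Arzel\`a--Ascoli theorem. The ambit $\mathrm{E}(\mathrm{M}(G))$ is the orbit closure of the identity map in the product flow $\mathrm{M}(G)^{\mathrm{M}(G)}$. By the Stone--Weierstrass theorem, $\mathfrak{A}(G)$ consists of the functions $g \mapsto F(g \cdot \mathrm{id})$ with $F \in \mathrm{C}(\mathrm{E}(\mathrm{M}(G)))$. We refer to~\cite{Aus} for background.

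A family $(U_{p})_{p \in P}$ as in Definition~\ref{def:restricted} will be called an \emph{$r$-separated covering family} from $\mathcal{U}$. Note that placing $U_{p}$ at $pg$, for a fixed $g \in G$, gives another such family. Also, an infinite family with the same covering property contains a finite one, by compactness.

Let $A$ be a compact metrizable space. A \emph{labelled net} is a map $x \colon \dom x \to A$ whose domain is a $1$-separated subset of $G$ with $d(g,\dom x) \leq 1$ for all $g \in G$. We identify labelled nets with their graphs and give the set $\Omega(A)$ of all of them the Chabauty--Fell topology of closed subsets of $G \times A$. So $x_{n} \to x$ means that every point of $x$ is a limit of points of the $x_{n}$, and that every cluster point of a sequence of points of the $x_{n}$ lies in $x$. With the action $(gx)(h) \defeq x(hg)$, the space $\Omega(A)$ is a metrizable flow. For every compactly supported $\psi \in \mathrm{C}(G \times A)$, the function
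\begin{equation}\label{eq:sums}
 \Omega(A) \longrightarrow \R, \qquad x \longmapsto \sum\nolimits_{h \in \dom x} \psi(h,x(h))
\end{equation}
is continuous. If $G$ is discrete, the labelled nets with domain $G$ form the shift $A^{G}$.

We use the local lemma in the following form~\cite[Corollary~5.1.2]{AS}. Consider finitely many events of probability at most $q$, each determined by some members of a family of independent random variables. If each event shares a variable with at most $D$ of the events, itself included, and $3qD \leq 1$, then with positive probability none of them occurs.

\section{Restricted flows}\label{sec:restricted}

\begin{lem}\label{lem:permanence}
Subflows, factors, and products of restricted flows are restricted.
\end{lem}

\begin{proof}
For subflows and factors, one extends or pulls back the given cover. Every open cover of a product is refined by a cover depending on finitely many coordinates, so it remains to treat $Y \times Z$ with $Y$ and $Z$ restricted. We may assume that the cover consists of the sets $U \times V$ with $U \in \mathcal{U}$ and $V \in \mathcal{V}$, where $\mathcal{U}$ and $\mathcal{V}$ are open covers of $Y$ and $Z$.

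Take an $r$-separated covering family $(V_{q})_{q \in Q}$ from $\mathcal{V}$, and let $R \defeq r + 2\max_{q \in Q} d(q,e)$. The cover $\bigvee_{q \in Q} q^{-1}\mathcal{U}$ of $Y$ has an $R$-separated covering family $(\bigcap_{q \in Q} q^{-1}U_{q,p})_{p \in P}$ with $U_{q,p} \in \mathcal{U}$. The points $qp$ are distinct and form an $r$-separated set. Given $(y,z)$, choose first $p$ such that $qpy \in U_{q,p}$ for all $q$, and then $q$ such that $qpz \in V_{q}$. Then $qp(y,z) \in U_{q,p} \times V_{q}$.
\end{proof}

The assumption that $G$ be SIN or connected enters through the next lemma.

\begin{lem}\label{lem:growth}
Let $G$ be SIN or a connected Lie group, and let $r>0$. There is a $2r$-separated sequence $(b_{j})_{j \geq 1}$ of distinct elements of $G$ with the following property. Given $\delta > 0$, let $M(n)$ be the largest size of a subset of $B(r)$ in which any two distinct elements $h,h'$ satisfy
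\[
 \exists i,j \leq n \colon \qquad (b_{i}b_{j}^{-1}) \, hh'^{-1} \, (b_{i}b_{j}^{-1})^{-1} \notin B(\delta) .
\]
Then $M(n)$ grows at most polynomially in $n$.
\end{lem}

\begin{proof}
If $G$ is SIN, then $B(\delta)$ contains a conjugation-invariant neighbourhood of $e$, and $M(n)$ is bounded for any choice of the sequence.

Let $G$ be a connected Lie group. We first find $b \in G$ generating a non-precompact subgroup such that all eigenvalues of $\Ad b$ have modulus one. Since $G$ is not compact, it has a closed subgroup isomorphic to $\R$~\cite{Iwa}, so some $a \in G$ generates a non-precompact subgroup. If $a$ does not qualify as $b$, then, after possibly inverting $a$, there is a non-zero $\xi$ in the Lie algebra with $\Ad(a^{m})\xi \to 0$. The operators $\ad(\Ad(a^{m})\xi)$ are conjugate to $\ad \xi$ and tend to zero, so $\ad \xi$ is nilpotent. It is non-zero, because $\Ad a$ fixes the centre of the Lie algebra. Hence $b \defeq \exp \xi$ has a unipotent adjoint with unbounded powers, as required.

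A non-precompact cyclic subgroup is closed and discrete~\cite[Theorem~9.1]{HR}. So $b_{j} \defeq b^{Nj}$ defines a $2r$-separated sequence for large $N$. There are constants $C,D \geq 1$ with $\Vert \Ad(b_{i}b_{j}^{-1}) \Vert \leq Cn^{D}$ for all $i,j \leq n$. Thus $h,h'$ as in the statement satisfy $hh'^{-1} \notin \exp \{ \zeta \mid \Vert \zeta \Vert < \theta_{n} \}$, where $\theta_{n} = cn^{-D}$ for a small constant $c>0$. The sets $\exp \{ \zeta \mid \Vert \zeta \Vert < \theta_{n}/3 \} \, h$ are then pairwise disjoint and lie in a fixed compact set. Comparing right Haar measures, we get $M(n) = O(n^{D \dim G})$.
\end{proof}

\begin{prop}\label{prop:minimal}
If $G$ is SIN or connected, then every minimal $G$-flow is restricted.
\end{prop}

\begin{proof}
Let $X$ be minimal, $\mathcal{U}$ a finite open cover of $X$, and $r>0$. If $G$ is connected, then it has arbitrarily small compact normal subgroups $N$ with $G/N$ a Lie group~\cite{MZ}. For small $N$, the cover $\mathcal{U}$ is refined by a cover pulled back from the minimal $G/N$-flow $X/N$, and sufficiently separated subsets of $G/N$ lift to $r$-separated subsets of $G$. So we may assume that Lemma~\ref{lem:growth} applies.

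By compactness, there are $\delta > 0$ and an open cover $\mathcal{W}$ of $X$ such that each set $kB(\delta)W$, with $k \in B(r)$ and $W \in \mathcal{W}$, lies in a member of $\mathcal{U}$. With $(b_{j})$ and $M$ as in Lemma~\ref{lem:growth}, fix $n$ such that
\[
 3 \, (1-|\mathcal{U}|^{-1})^{n} \, n^{2} M(n) \, \leq \, 1 .
\]
Choose $W_{1},\ldots,W_{n} \in \mathcal{W}$ such that $V \defeq \bigcap_{j \leq n} b_{j}^{-1}W_{j}$ is non-empty. By minimality, $X = Q^{-1}V$ for a finite $Q \subseteq G$. Let $\Gamma \subseteq Q$ be maximal subject to $\max_{j \leq n} d(b_{j}\gamma,b_{j}\gamma') \geq \delta$ for all distinct $\gamma,\gamma' \in \Gamma$, and let $\Lambda \subseteq G$ be a maximal $r$-separated set. For $\gamma \in \Gamma$ and $j \leq n$, choose
\[
 \lambda_{j}(\gamma) = kb_{j}\gamma \in \Lambda \ \text{ with } k \in B(r), \qquad U_{j}(\gamma) \in \mathcal{U} \ \text{ with } kB(\delta)W_{j} \subseteq U_{j}(\gamma) .
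\]
For fixed $\gamma$, the points $\lambda_{j}(\gamma)$ are distinct.

Now pick $U_{\lambda} \in \mathcal{U}$ uniformly and independently for $\lambda \in \Lambda$. The event that $U_{\lambda_{j}(\gamma)} \neq U_{j}(\gamma)$ for all $j \leq n$ has probability $(1-|\mathcal{U}|^{-1})^{n}$. For given $\lambda$ and $j$, at most $M(n)$ elements $\gamma$ satisfy $\lambda_{j}(\gamma) = \lambda$, because the corresponding points $b_{j}\gamma\lambda^{-1}$ form a set as in Lemma~\ref{lem:growth}. So each of our events shares a variable with at most $n^{2}M(n)$ of them. By the local lemma, we can fix an outcome in which none occurs.

Let $x \in X$. Take $g \in Q$ with $gx \in V$, then $\gamma \in \Gamma$ with $b_{j}\gamma \in B(\delta)b_{j}g$ for all $j \leq n$, and finally $j$ such that $\lambda \defeq \lambda_{j}(\gamma) = kb_{j}\gamma$ satisfies $U_{\lambda} = U_{j}(\gamma)$. Then $\lambda x \in kB(\delta)W_{j} \subseteq U_{\lambda}$.
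\end{proof}

We next record two reformulations of Definition~\ref{def:restricted}.

\begin{prop}\label{prop:proximal}
A metrizable flow $Y$ is restricted if and only if it is a subflow of a flow $Z$ containing a point $z$ proximal to every point of $Y$.
\end{prop}

\begin{proof}
Suppose that $Z$ and $z$ exist. Let $\mathcal{U}$ be an open cover of $Y$ and $\Lambda$ a maximal $r$-separated set. Choose an entourage $\alpha$ of $Z$ such that each set $\alpha[w] \cap Y$ $(w \in Z)$ lies in a member of $\mathcal{U}$. For $\lambda \in \Lambda$, pick $U_{\lambda} \in \mathcal{U}$ containing $\alpha[\lambda z] \cap Y$. Given $y \in Y$, proximality and the precompactness of $B(r)$ provide $g \in G$ with $(kgz,kgy) \in \alpha$ for all $k \in B(r)$. Some $\lambda \in \Lambda$ has the form $kg$, and then $\lambda y \in U_{\lambda}$.

Conversely, let $Y$ be restricted. Fix an embedding $\iota \colon Y \to \ell^{2}$, and identify $y \in Y$ with the function $g \mapsto \iota(gy)$. For $n \geq 1$, cover $Y$ by non-empty open sets within which any two such functions differ by less than $1/n$ on $B(n)$. Take a $(2n+3)$-separated covering family $(U_{p})_{p \in P_{n}}$ from this cover, and points $y_{p} \in U_{p}$. After translating the sets $P_{n}$, all the balls $B(n+1)p$ $(n \geq 1, \ p \in P_{n})$ have mutual distance at least $1$. Let $z \colon G \to \ell^{2}$ vanish outside these balls, and put
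\[
 z(gp) \defeq \min \{ 1, \, n+1-d(g,e) \} \, \iota(gy_{p}) \qquad (p \in P_{n}, \ g \in B(n+1)) .
\]
Then $z$ is uniformly continuous with precompact range. Its orbit closure, together with $Y$, is therefore a flow $Z$ under locally uniform convergence. For every $y \in Y$ and $n \geq 1$, there is $p \in P_{n}$ such that $py$ and $pz$ differ by less than $1/n$ on $B(n)$. So $y$ is proximal to $z$.
\end{proof}

\begin{prop}\label{prop:furstenberg}
Let $G$ be discrete and $H$ a non-trivial finite abelian group. A subshift $Y \subseteq H^{G}$ is restricted if and only if $Y + Z \neq H^{G}$ for every proper subshift $Z$.
\end{prop}

\begin{proof}
Let $Y$ be restricted, and let $Z$ omit a pattern $w \in H^{F}$, with $F \subseteq G$ finite. There are patterns $c_{p} \in H^{F}$ $(p \in P)$, with the sets $Fp$ pairwise disjoint, such that each $y \in Y$ satisfies $(py)|_{F} = c_{p}$ for some $p$. Choose $\xi \in H^{G}$ with $(p\xi)|_{F} = c_{p} + w$ for all $p \in P$. Then $w$ occurs in $\xi - y$ for every $y \in Y$, so $\xi \notin Y+Z$.

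For the converse, let $F \subseteq G$ be finite and non-empty, and let $\Lambda$ be a maximal $r$-separated set. The configurations that do not vanish identically on any right translate of $FB(r)$ form a proper subshift $Z$. Pick $\xi \notin Y+Z$. Every $y \in Y$ agrees with $\xi$ on some set $FB(r)g$, hence on $F\lambda$ for some $\lambda \in \Lambda$. Thus the cylinders given by $(\lambda\xi)|_{F}$ $(\lambda \in \Lambda)$ contain a covering family from the partition into $F$-cylinders.
\end{proof}

\section{Walks and schedules}\label{sec:walks}

Throughout this section, $Y$ is a restricted flow and $\ell \in \{ 2,3 \}$. The number $\ell$ will be the number of minimal points used to represent a point of $Y$.

\begin{definition}
A \emph{$Y$-graph} of arity $\ell$ is a finite non-empty set $S$ together with sets $E_{y} \subseteq S^{\ell}$ $(y \in Y)$ of \emph{$y$-edges}, such that
\begin{itemize}
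\item each $E_{y}$ is invariant under permutations of the coordinates, and
\item $\{ y \in Y \mid \varepsilon \in E_{y} \}$ is open for every $\varepsilon \in S^{\ell}$.
\end{itemize}
A \emph{walk} from $s_{0}$ to $s_{K}$ with \emph{labels} $y_{1},\ldots,y_{K}$ is a sequence of edges $\varepsilon_{t} \in E_{y_{t}}$ $(1 \leq t \leq K)$ such that the first two entries of $\varepsilon_{t}$ are $s_{t-1}$ and $s_{t}$, for some $s_{1},\ldots,s_{K-1} \in S$. Its \emph{vertices} are all the entries of its edges, third entries included. For $k \geq 1$, we call $S$ \emph{$k$-mixing} if any $s,s' \in S$ are joined by a walk with any prescribed labels $y_{1},\ldots,y_{k}$, and \emph{mixing} if this holds for some $k$.
\end{definition}

A non-empty subset of a $Y$-graph is a $Y$-graph, with those edges all of whose entries belong to the subset. By symmetry of the edges, walks can be reversed. In a $k$-mixing $Y$-graph, every element is the first entry of a $y$-edge for every $y$, so the graph is $K$-mixing for all $K \geq k$.

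For a finite non-empty set $P \subseteq G$, we make $S^{P}$ a $Y$-graph by declaring $(x_{1},\ldots,x_{\ell})$ a $y$-edge if $(x_{1}(p),\ldots,x_{\ell}(p))$ is a $py$-edge of $S$ for every $p \in P$. If $S$ is $k$-mixing, then so is $S^{P}$. For $s \in S$, we define subsets of $S^{P}$ by recursion:
\begin{align*}
 R_{0}(P,s) &\defeq \{ z \in S^{P} \mid s \in z(P) \}, \\
 R_{j+1}(P,s) &\defeq \{ z \in S^{P} \mid \forall y \in Y \ \exists z' \in R_{j}(P,s) \colon \text{some $y$-edge begins with } (z,z') \} .
\end{align*}
So $z \in R_{j}(P,s)$ means that, starting from $z$, one can force $s$ to appear after $j$ steps, when the labels are revealed one at a time. By symmetry, $z'$ may be put in any position of the edge other than the first.

\begin{lem}\label{lem:ready}
Let $S$ be a $k$-mixing $Y$-graph and $r>0$. There is a finite $r$-separated set $Q \subseteq G$ such that $R_{k}(Qg,s) = S^{Qg}$ for all $g \in G$ and $s \in S$.
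\end{lem}

\begin{proof}
A walk remains a walk when its labels are slightly perturbed. As $S$ is finite, $Y^{k}$ therefore has an open cover $\mathcal{U}$ with the following property: for $U \in \mathcal{U}$ and $s',s \in S$, there is one sequence of $\ell$-tuples which is a walk from $s'$ to $s$ for every label sequence in $U$. By Lemma~\ref{lem:permanence}, there is an $r$-separated covering family $(U_{q})_{q \in Q}$ from $\mathcal{U}$. Its right translates are covering families as well, so it suffices to treat $g = e$.

Let $z \in S^{Q}$ and $s \in S$. For each $q \in Q$, fix a walk from $z(q)$ to $s$ that is valid for all label sequences in $U_{q}$, and call it the plan at $q$. Given $y_{1},\ldots,y_{k}$, we build a walk in $S^{Q}$ from $z$ as follows. At step $t$, the coordinate $q$ uses the $t$-th tuple of its plan, provided that it has followed the plan so far and that this tuple is a $qy_{t}$-edge. Otherwise, it uses some fixed $qy_{t}$-edge beginning at its current position.

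The position $z_{t} \in S^{Q}$ reached after $t$ steps depends only on $y_{1},\ldots,y_{t}$. For some $q$ we have $(qy_{1},\ldots,qy_{k}) \in U_{q}$, and this coordinate follows its plan to the end. Hence $z_{k} \in R_{0}(Q,s)$, whatever the labels. By downward induction, $z_{t} \in R_{k-t}(Q,s)$ for all $t$, and in particular $z \in R_{k}(Q,s)$.
\end{proof}

The next result says that we can force every element of $S$ to appear without destroying the mixing property.

\begin{prop}\label{prop:key}
Let $S$ be a mixing $Y$-graph and $r>0$. There are a finite $r$-separated set $P \subseteq G$ containing $e$ and a mixing $Y$-graph $S' \subseteq S^{P}$ all of whose elements are surjective maps $P \to S$.
\end{prop}

\begin{proof}
Let $S$ be $k$-mixing, take $Q$ from Lemma~\ref{lem:ready}, and put $M \defeq 2^{3k}|S|$. Let $P$ be an $r$-separated disjoint union of $4M$ right translates of $Q$, chosen so that $e \in P$. We refer to these translates as \emph{blocks}.

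Let $I \defeq \{ 2,\ldots,\ell \}$, and let $I^{<n}$ be the set of words over $I$ of length less than $n$, the empty word included. A \emph{schedule} for $x \in S^{P}$ is an injective map $\sigma$ from $S \times I^{<k}$ to the set of blocks such that
\[
 x|_{\sigma(s,w)} \in R_{|w|}(\sigma(s,w),s) \qquad (s \in S, \ w \in I^{<k}) .
\]
A schedule uses at most $M$ blocks. Let $S'$ be the set of all $x \in S^{P}$ that have a schedule. Taking $w$ empty, we see that the elements of $S'$ are surjective.

\smallskip
\emph{Claim.} Let $\sigma$ be a schedule for $x$, let $\mathcal{B}$ be a set of $M$ blocks not used by $\sigma$, and let $y_{1},\ldots,y_{K} \in Y$, where $k \leq K \leq 2k$. One can prescribe $K$ steps on each block of $\mathcal{B}$, and the first $k$ steps on each block used by $\sigma$, starting from $x$ and with the given labels, so that the following holds. Every walk in $S^{P}$ from $x$ with labels $y_{1},\ldots,y_{K}$ that obeys these prescriptions has all its vertices in $S'$.

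\smallskip
To prove the claim, we name the vertices of a walk by words. The initial vertex is named by the empty word. For $i \in I$, the $i$-th entry of the $t$-th edge is named $2^{t-1}i$, where $2^{t-1}$ stands for the letter $2$ repeated $t-1$ times. The first entry of the $t$-th edge thus has the name $2^{t-1}$. Using the blocks in $\mathcal{B}$, extend $\sigma$ to an injective map on $S \times I^{<K+k}$.

On the block $B = \sigma(s,u)$, we choose the edges one after another. Call step $t$ \emph{active} if $2^{t-1}i$ is a prefix of $u$ for some $i \in I$ and $j \defeq |u|-t+1$ is at most $k$. At an active step, we choose a $y_{t}$-edge whose $i$-th entry lies in $R_{j-1}(B,s)$. This is possible because the current position lies in $R_{j}(B,s)$. Indeed, that follows from Lemma~\ref{lem:ready} if $j = k$, from the definition of a schedule if $j<k$ and $t=1$, and from the choice made at the preceding step, which was active, if $j<k$ and $t>1$. At all other steps, and on any remaining blocks of $\mathcal{B}$, we choose arbitrary edges.

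For the blocks of the original schedule we have $|u|<k$, so no step after the $k$-th is active there, and those steps can be left unprescribed. By construction, the vertex named $v$ has the schedule $(s,w) \mapsto \sigma(s,vw)$. This proves the claim.

\smallskip
The same construction, with $K=k$ and applied only to the words $u$ with $|u| \geq k$, needs no initial schedule. Starting from an arbitrary element of $S^{P}$, it produces a schedule for the vertex named $2^{k}$. Hence $S' \neq \emptyset$.

Finally, we show that $S'$ is $3k$-mixing. Let $x,\bar{x} \in S'$ have schedules $\sigma,\bar{\sigma}$, and let $y_{1},\ldots,y_{3k} \in Y$. Choose disjoint sets $\mathcal{B},\bar{\mathcal{B}}$ of $M$ blocks each, used by neither schedule. Apply the claim to $x,\sigma,\mathcal{B}$ with the labels $y_{1},\ldots,y_{k}$. Apply it also to $\bar{x},\bar{\sigma},\bar{\mathcal{B}}$ with the labels $y_{3k},y_{3k-1},\ldots,y_{k+1}$, and reverse the resulting prescriptions.

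On a block in $\bar{\mathcal{B}}$, only the last $2k$ of the $3k$ steps are now prescribed. On any other block, at most the first $k$ and the last $k$ steps are prescribed. In every case, the unprescribed steps form an interval of length at least $k$. Since $S^{B}$ is $k$-mixing for each block $B$, we can fill in these intervals and obtain a walk in $S^{P}$ from $x$ to $\bar{x}$ with labels $y_{1},\ldots,y_{3k}$. Its first $k$ edges have all their entries in $S'$ by the first application of the claim, and its last $2k$ edges by the second.
\end{proof}

\section{Minimal codings}\label{sec:codings}

The three theorems of the introduction will follow from a single construction, applied to three different alphabets.

\begin{definition}\label{def:code}
A \emph{code} of arity $\ell$ for a flow $Y$ is a sequence $A_{0},A_{1},\ldots$ of $Y$-graphs of arity $\ell$, with surjections $A_{n+1} \to A_{n}$, such that
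\begin{itemize}[leftmargin=11mm]
\item[(i)] $A_{0}$ is a singleton, and its only $\ell$-tuple is a $y$-edge for every $y$,
\item[(ii)] the surjections map $y$-edges to $y$-edges,
\item[(iii)] every walk of length at least $3$ in $A_{n}$ is the image of a walk in $A_{n+1}$ with the same labels, whose initial and final vertices may be prescribed arbitrarily above the given ones.
\end{itemize}
We put $A \defeq \varprojlim A_{n}$ and write $\pi_{m}$ for the projection to $A_{m}$, whether from $A$ or from $A_{n}$ with $n \geq m$.
\end{definition}

\begin{thm}\label{thm:coding}
Let $Y$ be a restricted flow and $(A_{n})$ a code of arity $\ell \in \{ 2,3 \}$ for $Y$. There are a minimal subflow $X \subseteq \Omega(A)$ and a set $\Delta \subseteq G$ with $B(1)\Delta = G$ such that the following holds. For every $y \in Y$, there are $x_{1},\ldots,x_{\ell} \in X$ with domain $\Delta$ such that
\[
 (\pi_{n}x_{1}(h),\ldots,\pi_{n}x_{\ell}(h)) \ \text{ is an $hy$-edge of } A_{n} \qquad (h \in \Delta, \ n \geq 0) .
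\]
\end{thm}

\begin{proof}
We recursively construct finite $1$-separated sets $T_{n} \ni e$, mixing $Y$-graphs $S_{n} \subseteq A_{n}^{T_{n}}$, and sets $L_{m,n} \subseteq T_{n}$ $(0 \leq m \leq n)$ with $e \in L_{m,n}$ and $L_{n,n} = \{ e \}$. Writing $\rho_{m} \defeq 2\diam T_{m} + 1$, we require the following.
\begin{itemize}[leftmargin=11mm]
\item[(a)] If $h \in L_{m,n}$, then $T_{m}h \subseteq T_{n}$, and for every $s \in S_{n}$ the map $c \mapsto \pi_{m}s(ch)$ on $T_{m}$ belongs to $S_{m}$.
\item[(b)] If $m \leq n$, $g \in G$ and $d(T_{m}g,T_{n}) < 1$, then $d(g,L_{m,n}) < \rho_{m}$.
\item[(c)] For $n \geq 1$, there is $C_{n} \subseteq T_{n}$ with $B(n) \subseteq B(1)C_{n}$ and the following property: for all $s,s' \in S_{n}$, there is $p \in T_{n}$ such that $C_{n}p \subseteq T_{n}$ and $s(cp) = s'(c)$ for all $c \in C_{n}$.
\end{itemize}
For $m=n$, conditions (a) and (b) hold automatically. We start with $T_{0} \defeq \{ e \}$ and $S_{0} \defeq A_{0}^{T_{0}}$.

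Suppose that the construction has been carried out up to $n$. A \emph{tile} of \emph{level} $m \leq n$ is a pair $(m,g)$ with $g \in G$, which we think of as the set $T_{m}g$. For $j \leq m$, its \emph{$j$-anchors} are the points of $L_{j,m}g$. We build a family $\mathcal{P}$ of tiles, beginning with $(n,e)$ and proceeding in stages $m = n,n-1,\ldots,0$. At stage $m$, we add a maximal collection of tiles $(m,g)$ whose points $g$ have distance at least $\rho_{m}$ from each other and from all $m$-anchors of the tiles already present. By (b), distinct tiles of $\mathcal{P}$ are at distance at least $1$. By maximality,
\begin{equation}\label{eq:anchors}
 \text{every $g \in G$ is at distance less than $\rho_{m}$ from an $m$-anchor of a tile in } \mathcal{P} \qquad (m \leq n) .
\end{equation}

Let $\mathcal{Q}_{0}$ consist of the tiles of $\mathcal{P}$ that meet $B(n+2)$. For $1 \leq m \leq n$, obtain $\mathcal{Q}_{m}$ from $\mathcal{Q}_{m-1}$ by adding all tiles of $\mathcal{P}$ of level at least $m$ that are at distance less than $2\rho_{m}$ from a tile of $\mathcal{Q}_{m-1}$. These families are finite. Let $C \defeq C_{n+1}$ be the union of the tiles in $\mathcal{Q}_{n}$, and let $L_{m}$ be the set of their $m$-anchors. Then $C$ is $1$-separated, and $e \in L_{m}$ because $(n,e) \in \mathcal{Q}_{0}$. Since $\rho_{0} = 1$, statement~\eqref{eq:anchors} gives $B(n+1) \subseteq B(1)C$. Moreover,
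\begin{equation}\label{eq:fringe}
 d(T_{m}g,C) < 1 \quad \Longrightarrow \quad d(g,L_{m}) < \rho_{m} \qquad (m \leq n, \ g \in G) .
\end{equation}
Indeed, let $T_{m}g$ be at distance less than $1$ from a tile $\tau \in \mathcal{Q}_{n}$. If $\tau$ has level at least $m$, then (b) applies. Otherwise $\tau \in \mathcal{Q}_{m-1}$, and $g$ is at distance less than $\diam T_{m} + 1 \leq \rho_{m}$ from $\tau$. The $m$-anchor near $g$ given by~\eqref{eq:anchors} then belongs to a tile of level at least $m$ at distance less than $2\rho_{m}$ from $\tau$. That tile lies in $\mathcal{Q}_{m}$, which proves~\eqref{eq:fringe}.

Let $\Sigma \subseteq A_{n+1}^{C}$ be the set of all $s$ such that, for every $(m,g) \in \mathcal{Q}_{n}$, the map $c \mapsto \pi_{m}s(cg)$ on $T_{m}$ belongs to $S_{m}$. This set is non-empty. We check that it is mixing. Choose $K \geq 3$ such that $S_{0},\ldots,S_{n}$ are $K$-mixing, and consider two elements of $\Sigma$ and labels $y_{1},\ldots,y_{K}$. On each tile $(m,g)$, their projections are joined by a walk in $S_{m}$ with labels $gy_{1},\ldots,gy_{K}$. At a point $h$ of the tile, this is a walk in $A_{m}$ with labels $hy_{1},\ldots,hy_{K}$. By repeated use of~(iii), it lifts to a walk in $A_{n+1}$ with the required end vertices. Together, these lifts form a walk whose vertices all lie in $\Sigma$.

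Now apply Proposition~\ref{prop:key} to $\Sigma$ with $r \defeq 2\diam C + 1$, obtaining $P$ and $S' \subseteq \Sigma^{P}$. The sets $Cp$ $(p \in P)$ have mutual distance at least $1$. Put
\[
 T_{n+1} \defeq CP, \qquad L_{m,n+1} \defeq L_{m}P \quad (m \leq n) .
\]
Sending $x$ to the map $cp \mapsto x(p)(c)$ identifies the $Y$-graphs $(A_{n+1}^{C})^{P}$ and $A_{n+1}^{T_{n+1}}$, and we let $S_{n+1}$ be the image of $S'$. Condition (a) follows from the definition of $\Sigma$ and the inductive hypothesis, (b) from~\eqref{eq:fringe}, and (c) from $e \in C \cap P$ and the surjectivity of the elements of $S'$. This completes the recursion.

The sets $T_{n}$ increase, and $\Delta \defeq \bigcup_{n} T_{n}$ is $1$-separated with $B(1)\Delta = G$. Call $x \colon \Delta \to A$ \emph{admissible} if $\pi_{n}x|_{T_{n}} \in S_{n}$ for all $n$. Let $y \in Y$. Each $S_{n}$ is mixing and so has a $y$-edge. By (a) and (ii), restriction and projection map $y$-edges of $S_{n+1}$ to $y$-edges of $S_{n}$. K\"onig's lemma therefore yields admissible $x_{1},\ldots,x_{\ell}$ with the edge property asserted in the theorem.

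It remains to show that all admissible maps lie in one minimal subflow of $\Omega(A)$. Let $x,x'$ be admissible, and let $X$ be the orbit closure of $x$. For $m \geq 1$, put
\[
 N_{m} \defeq \{ w \in \Omega(A) \mid \dom w \cap B(m) = \Delta \cap B(m), \text{ and } \pi_{m}w = \pi_{m}x' \text{ on this set} \} .
\]
These sets are closed and decreasing, and their intersection is $\{ x' \}$. Note that a $1$-separated set containing $C_{m}$ meets $B(m)$ exactly in $C_{m} \cap B(m)$, because $B(m) \subseteq B(1)C_{m}$.

Let $g \in G$. For large $n$ we have $d(g,T_{n}) < 1$, so (b) gives $h \in L_{m,n}$ with $d(g,h) < \rho_{m}$. By (a) and (c), there is $p \in T_{m}$ such that $C_{m}ph \subseteq \Delta$ and $\pi_{m}x(cph) = \pi_{m}x'(c)$ for all $c \in C_{m}$. In view of the preceding observation, $phx \in N_{m}$. Since $d(g,ph) < 2\rho_{m}$, it follows that $gx$ lies in the compact set $\overline{B(2\rho_{m})} \, N_{m}$. Hence this set contains $X$. So every orbit in $X$ meets every $N_{m}$, and every orbit closure in $X$ contains $x'$. This shows that $x' \in X$, and, taking $x' = x$, that $X$ is minimal.
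\end{proof}

We can now prove the results stated in the introduction, beginning with the simplest code.

\begin{proof}[Proof of Theorem~\ref{thm:subshifts}]
If $X$ is minimal, then $X+X+X$ is a factor of $X^{3}$, and its subflows are restricted by Proposition~\ref{prop:minimal} and Lemma~\ref{lem:permanence}.

Conversely, let $Y$ be restricted. For $n \geq 1$, put $A_{n} \defeq H$, with the identity as bonding map, and let $(a,b,c)$ be a $y$-edge if $a+b+c = y(e)$. Any two elements begin a $y$-edge, so this is a code of arity $3$. Apply Theorem~\ref{thm:coding}. As $d$ is integer-valued, $\Delta = G$, and so $X$ is a minimal subshift of $H^{G}$. The edge property says that $x_{1}(h)+x_{2}(h)+x_{3}(h) = (hy)(e) = y(h)$ for all $h \in G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:functions}]
The implication (3)$\Longrightarrow$(1) is trivial.

(1)$\Longrightarrow$(2). The flow $\mathrm{E}(\mathrm{M}(G))$ is restricted by Proposition~\ref{prop:minimal} and Lemma~\ref{lem:permanence}. If $f(g) = F(g \cdot \mathrm{id})$ with $F \in \mathrm{C}(\mathrm{E}(\mathrm{M}(G)))$, then $q \mapsto (g \mapsto F(gq))$ is a factor map from $\mathrm{E}(\mathrm{M}(G))$ onto $Y_{f}$.

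(2)$\Longrightarrow$(3). Let $Y \defeq Y_{f}$ and $\beta(g) \defeq \max \{ 0, 2-d(g,e) \}$. Let $V$ be the Banach space of continuous functions on $G$ that vanish outside $B(2)$, with the supremum norm. The map $F \colon Y \to V$, $y \mapsto \beta y$, is continuous.

We choose finite sets $D_{1},D_{2},\ldots \subseteq V$ recursively and put $A_{n} \defeq D_{1} \times \cdots \times D_{n}$. A triple $(a,b,c) \in A_{n}^{3}$ is a $y$-edge if its \emph{residuals}
\[
 r_{i} \defeq F(y) - \sum\nolimits_{j \leq i} (a_{j}+b_{j}+c_{j})
\]
satisfy $\Vert r_{i} \Vert < 2^{-i}$ for $1 \leq i \leq n$. Given $D_{1},\ldots,D_{n}$, the set of the residuals $r_{n}$ of all $y$-edges of $A_{n}$, for all $y \in Y$, is totally bounded; for $n=0$ it is $F(Y)$. Take a finite subset $N$ of it such that each of these residuals is at distance less than $2^{-n-1}$ from $N$, and put
\[
 N' \defeq N \cup (-N) \cup \{ 0 \}, \qquad D_{n+1} \defeq N'+N'+N' .
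\]
To verify (iii), consider a walk of length $K \geq 3$ in $A_{n}$, and let $s_{0},s_{K} \in D_{n+1}$ be the prescribed last coordinates of its end vertices. Choose $v_{t} \in N$ at distance less than $2^{-n-1}$ from the last residual of the $t$-th edge. Put $s_{1} \defeq v_{1}$, $s_{K-1} \defeq v_{K}$, and $s_{t} \defeq 0$ for $1<t<K-1$. Then $w_{t} \defeq v_{t}-s_{t-1}-s_{t}$ belongs to $D_{n+1}$ for every $t$; in particular, $w_{1} = -s_{0}$ and $w_{K} = -s_{K}$. Appending $(s_{t-1},s_{t},w_{t})$ to the $t$-th edge gives the required lift. So we have a code.

For $n \geq 1$, the elements of $D_{n+1}$ have norm at most $3 \cdot 2^{-n}$. Hence $\val(a) \defeq \sum_{n} a_{n}$ defines a continuous map $A \to V$. Theorem~\ref{thm:coding}, applied to $y = f$, provides a minimal flow $X \subseteq \Omega(A)$ and $x_{1},x_{2},x_{3} \in X$ with domain $\Delta$ such that
\[
 \val(x_{1}(h)) + \val(x_{2}(h)) + \val(x_{3}(h)) \, = \, F(hf) \qquad (h \in \Delta) .
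\]
For $x \in X$, define
\[
 \Phi(x) \defeq \frac{\sum_{h \in \dom x} \val(x(h))(h^{-1})}{\sum_{h \in \dom x} \beta(h^{-1})} .
\]
The denominator is at least $1$, and both sums are of the form~\eqref{eq:sums}. So $\Phi$ is continuous. As $F(hf)(gh^{-1}) = \beta(gh^{-1})f(g)$, we obtain
\[
 \sum_{i=1}^{3} \Phi(gx_{i}) \, = \, \frac{\sum_{h \in \Delta} F(hf)(gh^{-1})}{\sum_{h \in \Delta} \beta(gh^{-1})} \, = \, f(g) \qquad (g \in G) .
\]

For the last assertion, we have seen that $\mathrm{E}(\mathrm{M}(G))$ is restricted. If $(Y,y_{0})$ is a restricted ambit and $f(g) = F(gy_{0})$ with $F \in \mathrm{C}(Y)$, then $Y_{f}$ is a factor of $Y$, whence $f \in \mathfrak{A}(G)$. By Gelfand duality, $(Y,y_{0})$ is a factor of the ambit $\mathrm{E}(\mathrm{M}(G))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flows}]
The implication (3)$\Longrightarrow$(1) is trivial, (1)$\Longrightarrow$(2) follows from Proposition~\ref{prop:minimal} and Lemma~\ref{lem:permanence}, and (2)$\Longleftrightarrow$(4) is Proposition~\ref{prop:proximal}.

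(2)$\Longrightarrow$(3). Fix a compatible metric on $Y$. For $i \geq 1$, take an open cover $(O_{i,c})_{c \in \mathbb{F}_{i}}$ of $Y$ by sets of diameter at most $1/i$, indexed by some finite field $\mathbb{F}_{i}$. On $\mathbb{F}_{i}^{2}$, consider the symmetric pairing
\[
 \langle (u,v),(u',v') \rangle \defeq uu'+v+v' .
\]
Let $A_{n} \defeq \prod_{i \leq n} \mathbb{F}_{i}^{2}$, and let $(a,b)$ be a $y$-edge if $y \in O_{i,\langle a_{i},b_{i} \rangle}$ for all $i \leq n$.

To verify (iii), it suffices to join any $s_{0},s_{K} \in \mathbb{F}_{i}^{2}$, for $K \geq 3$, by a sequence with prescribed values $\langle s_{t-1},s_{t} \rangle$. Choose $s_{1},\ldots,s_{K-2}$ in turn. The first coordinate of each of them is free, so we can make that of $s_{K-2}$ different from that of $s_{K}$. The two conditions on $s_{K-1}$ then form a non-singular linear system. So we have a code of arity $2$.

Let $X$ be given by Theorem~\ref{thm:coding}, and let $J$ be the set of all $(x,x',y) \in X \times X \times Y$ such that $\dom x = \dom x'$ and
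\[
 hy \in \overline{O_{i,\langle x(h)_{i},x'(h)_{i} \rangle}} \qquad (h \in \dom x, \ i \geq 1) .
\]
This set is closed and invariant, and it projects onto $Y$. Since the diameters of the sets $O_{i,c}$ tend to zero, $y$ is determined by $(x,x')$. Thus $J$ is isomorphic to a subflow of $X \times X$.
\end{proof}

\section{Entropy and sums of two minimal functions}\label{sec:entropy}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
We show that $Y$ is restricted in both cases. The conclusions then follow from Theorems~\ref{thm:functions} and~\ref{thm:flows} and Lemma~\ref{lem:permanence}. Let $\mathcal{U}$ be a finite open cover of $Y$ and $r>0$.

(1) Let $F$ run through a F\o lner sequence. Each $F$ contains an $r$-separated set $P$ with $|P| \geq |F|/|B(r)|$. As the entropy is zero, $\bigvee_{p \in P} p^{-1}\mathcal{U}$ has a subcover with $\exp(o(|F|))$ members. Choose $U_{p} \in \mathcal{U}$ $(p \in P)$ uniformly and independently. For a given member $\bigcap_{p \in P} p^{-1}V_{p}$ of the subcover, the probability that $U_{p} \neq V_{p}$ for all $p$ is $(1-|\mathcal{U}|^{-1})^{|P|}$. By the union bound, for large $F$ some outcome avoids all these events, and it is a covering family.

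(2) By Proposition~\ref{prop:minimal}, each minimal subflow has an $r$-separated covering family from $\mathcal{U}$. Moving these families far apart, we get an $r$-separated family $(U_{p})_{p \in P}$ such that $W \defeq \bigcup_{p \in P} p^{-1}U_{p}$ contains every minimal subflow of $Y$. Let $R \defeq r+2\max_{p \in P} d(p,e)$, and let $\Lambda$ be a maximal $R$-separated set. The orbit of any $y \in Y$ accumulates on a minimal subflow. So $B(R)gy \subseteq W$ for some $g \in G$, and hence $\lambda y \in W$ for some $\lambda \in \Lambda$. Placing $U_{p}$ at $p\lambda$ for all $p \in P$ and $\lambda \in \Lambda$ thus gives an $r$-separated family with the covering property.

For the last assertion, let $(Y,T)$ be a subshift of finite type or a $\mathrm{C}^{1+\alpha}$ surface diffeomorphism, with positive entropy. Then some power $T^{N}$ has a closed invariant set on which it is conjugate to the full shift on two symbols; for diffeomorphisms, this is Katok's theorem~\cite{Kat}. Let $K_{0},K_{1}$ be the two parts of this set given by the symbol at the origin. Take an open cover $\mathcal{U}$ of $Y$ none of whose members meets both $T^{j}K_{0}$ and $T^{j}K_{1}$ for any $0 \leq j < N$.

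Let $P \subseteq \Z$ be finite with gaps at least $N$, and let $U_{p} \in \mathcal{U}$ for $p \in P$. Write $p = Nm_{p}+j_{p}$ with $0 \leq j_{p} < N$, and choose $c_{p} \in \{ 0,1 \}$ with $U_{p} \cap T^{j_{p}}K_{c_{p}} = \emptyset$. The integers $m_{p}$ are distinct, so some $y$ satisfies $T^{Nm_{p}}y \in K_{c_{p}}$ for all $p$. Then $T^{p}y \notin U_{p}$ for all $p$. Hence $Y$ is not restricted, and Theorem~\ref{thm:flows} applies.
\end{proof}

The number three in Theorems~\ref{thm:functions} and~\ref{thm:subshifts} is optimal.

\begin{prop}\label{prop:sharp}
There is $y \in \{ 0,1 \}^{\Z}$, with orbit closure of zero entropy, which is neither a sum of two real minimal functions nor a sum modulo $2$ of two minimal binary sequences.
\end{prop}

\begin{proof}
Let $(r_{k},N_{k})_{k \geq 0}$ list every pair of integers $0 \leq r < N$ infinitely often. Let $y$ vanish on the non-positive integers and agree with the indicator function of $r_{k}+N_{k}\Z$ on $[2^{k},2^{k+1})$. A window of length $n$ meets at most $\log_{2} n + 3$ of these pieces, and on each of them $y$ is the indicator function of an arithmetic progression. So $y$ has $n^{O(\log n)}$ words of length $n$, and the entropy is zero.

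Suppose that $y = x+x'$, in either sense, with $x$ and $x'$ minimal. Let $T$ be the shift, let $X,X'$ be the orbit closures of $x,x'$, and let $J$ be that of $(x,y)$. Fix $N \geq 1$. The $T^{N}$-orbit closure $X_{0}$ of $x$ is $T^{N}$-minimal, and $X = \bigcup_{r<N} T^{r}X_{0}$. Shifting by integers congruent to $r$ modulo $N$ into the middle of the pieces with $(r_{k},N_{k}) = (r,N)$, we find a point $(w,\mathbf{1}_{N\Z}) \in J$ with $w \in T^{r}X_{0}$. As $\mathbf{1}_{N\Z}$ is fixed by $T^{N}$, it follows that $T^{r}X_{0} \times \{ \mathbf{1}_{N\Z} \} \subseteq J$ for every $r$. Letting $N \to \infty$, we obtain $X \times \{ \mathbf{1}_{\{0\}} \} \subseteq J$, and therefore $\mathbf{1}_{\{0\}} - X \subseteq X'$.

By symmetry and shift-invariance, also $\mathbf{1}_{\{n\}} - X' \subseteq X$ for all $n \in \Z$. So $X$ is invariant under adding $\mathbf{1}_{\{n\}} - \mathbf{1}_{\{0\}}$. In the real case, this contradicts the boundedness of $X$. In the binary case, it makes $X$ the full shift, which is not minimal.
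\end{proof}

We close with a limitation of our results and a question.

\begin{remark}\label{rem:final}
Proposition~\ref{prop:minimal} does not extend to all locally compact groups. The group $G = (\Z/2\Z)^{\Z} \rtimes \Z$, with compact first factor, acts transitively on $X = (\Z/2\Z)^{\Z}$ by translations and shifts. The elements $p$ of a sufficiently separated set have distinct $\Z$-components, so the values $(px)(0)$ can be prescribed at will, and $X$ is not restricted. We do not know whether $\mathfrak{A}(G)$ nevertheless consists of the sums of three minimal functions for every locally compact group $G$. It would also be interesting to find the right substitute for Definition~\ref{def:restricted} for general Polish groups. Any such substitute has to take concentration into account, since for a L\'evy group all minimal functions are constant.
\end{remark}

\end{document}
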